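\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A sampling duality for Wright-Fisher and branching heat equations with measurable drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stochastic heat equations with Wright-Fisher or branching noise describe allele frequencies and population densities along a line. The noise degenerates at the boundary of the state space, and weak well-posedness has so far required structural conditions on the drift. In this paper these conditions are removed. For any number of loci, alleles or species, uniqueness in law holds for every bounded Borel drift, and a solution exists whenever the drift does not point out of the state space. For a single autonomous equation, the latter condition is also necessary. The proof compares finite samples taken from two solutions, in a total variation distance weighted by the length of the neutral genealogy. For branching of stable index $p<1+2/d$ in dimension $d$, the same argument leads to a sharp threshold: uniqueness holds for all bounded Borel drifts if and only if $p>1+2/(d+2)$.
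\end{abstract}

\section{Introduction}

The heat equation with Wright-Fisher noise was obtained by Shiga \cite{Shiga88} as a continuum version of the stepping stone model. The frequency $u(t,x)$ of an allele at position $x\in\R$ solves
\begin{equation}\label{scalarWF}
\partial_t u=\tfrac12\partial_x^2u+b(u)+\sqrt{u(1-u)}\,\dot W,
\end{equation}
where $\dot W$ is space-time white noise and $b$ models mutation and selection. The density of a super-Brownian motion with density dependent immigration or removal solves the related equation
\begin{equation}\label{scalarBR}
\partial_t u=\tfrac12\partial_x^2u+b(u)+\sqrt{u}\,\dot W.
\end{equation}
With several loci, alleles or species, both equations become systems of the form
\begin{equation}\label{SPDE}
\partial_t u=\tfrac12\partial_x^2u+b(t,x,u)+D^{1/2}(u)\,\dot W,
\end{equation}
where the covariance matrix $D$ is described in the next section.

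With additive noise, the scalar heat equation is well posed for every bounded measurable drift, see \cite{GP}. The problem considered here is whether the degenerate noises above have the same regularising effect, in the sense of weak solutions. Girsanov's theorem cannot remove a drift that is much larger than the noise near the boundary. Without the space variable the answer is negative: the Wright-Fisher diffusion with drift $\one_{\{z>0\}}-z$, started at $0$, is not unique in law, see \cite{BMS25}.

For \eqref{scalarWF}, uniqueness was proved by moment duality for certain quadratic drifts in \cite{Shiga88}, and for a class of analytic drifts in \cite{AT}. Drifts with $|b(z)|\le C\sqrt{z(1-z)}$ were treated by a change of measure in \cite{MMR}. Barnes, Mytnik and Sun \cite{BMS25} allowed power series that are non-Lipschitz or discontinuous at an endpoint. The strongest result, to our knowledge, is that of Koskela and Tough \cite{KT}, who prove weak well-posedness for all Borel drifts such that
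\begin{equation}\label{onesided}
-Cz\le b(z)\le C(1-z).
\end{equation}
This condition allows the drift to be represented by a voting rule applied at a bounded rate. It excludes, for example, the absorbing drifts $-z^q$, $0<q<1$. Less is known for \eqref{scalarBR}. Mytnik and Weinberger \cite{MW} treat drifts that are the sum of a step at $0$ and the Laplace transform of a signed measure, and hence analytic on $(0,\infty)$. All these results concern a single equation.

In this paper the problem is solved for bounded drifts. Theorem \ref{thm:main} states that \eqref{SPDE} has at most one solution in law for every bounded Borel $b$, and exactly one if $b$ does not point out of the state space. In particular, \eqref{scalarWF} is well posed if and only if $b(0)\ge0\ge b(1)$, and \eqref{scalarBR} is well posed if and only if $b(0)\ge0$. Theorem \ref{thm:stable} determines, in every dimension, which stable branching noises enforce uniqueness for all bounded Borel drifts.

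The starting point is the duality of Favero, Hult and Koski \cite{FHK} for the coupled Wright-Fisher diffusion. They apply the generator to the moments associated with a typed sample and use the fact that the frequencies at each locus sum to one. An interaction between loci then becomes a simultaneous branching in otherwise independent genealogies, and an exponential weight shows that coalescence controls the branching. Here an arbitrary drift is regarded as a simultaneous branching at all loci, into a sample so large that it reveals the local frequencies. The coefficients of this branching have both signs, and the branching process is never constructed. Instead, one branching step is shown to contract a weighted distance between two solutions.

Several other ideas are borrowed. General functions of a sample serve as duality functions in \cite{CHS,KT}, and Poisson samples of superprocesses appear, for example, in \cite{FS}. Signed duals are used in \cite{AT,BMS25,MW}. The observation that regularisation comes from the integrable rate $s^{-1/2}$, at which lineages started from one point come down from infinity, is due to Barnes, Mytnik and Sun \cite{BMS24,BMS25}. Bounding a distance between two solutions by a fraction of itself is a standard technique for martingale problems, see \cite{BP}, and Borel drifts are reached by pointwise limits also in \cite{KT}. The new ingredients are the weighted distance, with the estimate \eqref{weight} that makes it contract, and the bound on one-point laws in Lemma \ref{lem:dom}.

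Section \ref{prelim} defines the equations. Section \ref{outline} introduces the duality function and states two properties of the neutral dual processes, which are proved in Section \ref{neutral}. The main results are stated in Section \ref{main} and proved in Section \ref{proofs}. Section \ref{examples} contains examples, and the Appendix contains a monotone coupling.

\section{Preliminaries on the equations}\label{prelim}

Let $I$ be a set of $M<\infty$ types, and put $|z|=\sum_i|z_i|$ for $z\in\R^I$. Two cases are considered.
\begin{itemize}
\item[(WF)] The set $I$ is the disjoint union of the allele sets $I_1,\dots,I_L$ of $L$ loci, and
\[
\cS=\Big\{z\in[0,1]^I:\ \sum_{i\in I_l}z_i=1,\ l=1,\dots,L\Big\}.
\]
If $i$ and $j$ belong to the same locus, then $D_{ij}(z)=z_i(\delta_{ij}-z_j)$. Otherwise $D_{ij}=0$.
\item[(BR)] The state space is $\cS=[0,\infty)^I$, and $D_{ij}(z)=\delta_{ij}z_i$.
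\end{itemize}
A function $b:[0,\infty)\times\R\times\cS\to\R^I$ is called \emph{inward} if $b_i(t,x,z)\ge0$ whenever $z_i=0$ and if, in case (WF), $\sum_{i\in I_l}b_i=0$ for all $l$.

Let $\cC$ be the set of continuous $w:\R\to\cS$ with $\sup_xe^{-c|x|}|w(x)|<\infty$ for every $c>0$, with the topology given by these norms. Let $\cD$ be the set of $C^2$ functions that decay, together with their first two derivatives, faster than every exponential. The heat semigroup and its kernel are denoted by $P_t$ and $p_t$. Fix a smooth probability density $\chi$ supported in $[-1,1]$ and put $\chi_\eps=\eps^{-1}\chi(\cdot/\eps)$.

Let $\beta(t,x)$ be a bounded, progressively measurable, $\R^I$-valued random field. A continuous adapted $\cC$-valued process $u$ \emph{has drift} $\beta$ if, for $\varphi\in C_c^\infty(\R)$,
\begin{equation}\label{MP}
\mathcal M^i_t(\varphi)=\ip{u_i(t)}{\varphi}-\ip{u_i(0)}{\varphi}-\int_0^t\big(\tfrac12\ip{u_i(s)}{\varphi''}+\ip{\beta_i(s)}{\varphi}\big)ds
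\end{equation}
are local martingales with $[\mathcal M^i(\varphi),\mathcal M^j(\psi)]_t=\int_0^t\ip{D_{ij}(u(s))}{\varphi\psi}ds$. The initial state may be random. The process is a \emph{solution} of \eqref{SPDE} if $\beta(t,x)=b(t,x,u(t,x))$.

This is the usual notion of weak solution. As in \cite{Shiga94}, \eqref{MP} extends to time dependent test functions in $\cD$ and is equivalent to the mild form. In particular, $Z_i(r,x)=P_{t-r}u_i(r)(x)$, $0\le r\le t$, is a continuous semimartingale with drift $P_{t-r}\beta_i(r)(x)\,dr$ and
\begin{equation}\label{mild}
d[Z_i(\cdot,x),Z_j(\cdot,x')]_r=\int p_{t-r}(x-y)p_{t-r}(x'-y)D_{ij}(u(r,y))\,dy\,dr.
\end{equation}
The following standard compactness result is also needed.

\begin{lemma}\label{lem:tight}
Let $u^n$ be solutions with uniformly bounded drifts $b^n$, with continuous covariances $D^n$ in place of $D$, and with deterministic initial states that converge in $\cC$. Assume that $D^n_{ii}(z)\le z_i$ and that $D^n\to D$ locally uniformly. Then the laws of $u^n$ are tight in $C([0,\infty),\cC)$, and
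\begin{equation}\label{moments}
\sup_n\sup_{t\le t_0,\,x\in\R}e^{-|x|}\,\E|u^n(t,x)|^k<\infty,\qquad k,t_0\ge1.
\end{equation}
If also $u^n\to u$ almost surely, and $b^n(t,x,u^n(t,x))\to b(t,x,u(t,x))$ in probability for all $t>0$ and $x$, then $u$ solves \eqref{SPDE}.
\end{lemma}

Tightness and \eqref{moments} follow from the estimates in \cite[Sect.~6]{Shiga94}, applied to each coordinate; these use only the growth bounds on the coefficients. The last assertion holds because \eqref{moments} makes the martingales \eqref{MP} and their products uniformly integrable.

\section{Outline of the duality argument}\label{outline}

A \emph{design} $\alpha$ specifies how a finite random \emph{sample} $\eta$ is taken from a state $w\in\cC$. Each design defines a finite measure $\alpha(dy)$ on $\R$, with total mass $|\alpha|$. Two designs can be added, and there are special designs $\gamma_m^y$, $m\ge1$, which take a large sample at the point $y$.
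\begin{itemize}
\item[(WF)] A design is a list $\alpha=((l_k,x_k))_{k\le n}$ of genes, each with a locus and a position, and $\alpha(dy)=\sum_k\delta_{x_k}(dy)$. The sample consists of independent types $\eta_k\in I_{l_k}$, with $\eta_k=i$ having probability $w_i(x_k)$. The sum $\alpha\oplus\alpha'$ is the concatenation. The design $\gamma^y_m$ consists of $m$ genes of each locus, all placed at $y$.
\item[(BR)] A design is a non-negative function $\alpha\in\cD$, $\alpha\not\equiv0$, and $\alpha(dy)=\alpha(y)dy$. The sample is a Poisson process on $I\times\R$ with intensity $w_i(y)\alpha(y)dy$. Here $\alpha\oplus\alpha'=\alpha+\alpha'$ and $\gamma_m^y=m\chi_{1/m}(\cdot-y)$.
\end{itemize}
For a bounded measurable function $f$ of the sample, with supremum norm $\|f\|$, the duality function $F(w;\alpha,f)$ is defined as the mean of $f(\eta)$. Two elementary facts will be used.
\begin{itemize}
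\item[(S1)] Let $\eta,\eta'$ be independent samples from $w$ with designs $\alpha,\alpha'$. The mean of $g(\eta,\eta')$ equals $F(w;\alpha\oplus\alpha',f)$ for some $f$ that does not depend on $w$ and has $\|f\|\le\|g\|$. In case (BR), $f$ is obtained by assigning each point $(i,y)$ independently to the first sample with probability $\alpha(y)/(\alpha(y)+\alpha'(y))$.
\item[(S2)] For a sample $\eta$ from $w$ with design $\gamma_m^y$, let $\hat z_m(\eta)\in\cS$ be the vector of type counts divided by $m$. Then $\hat z_m(\eta)\to w(y)$ in probability as $m\to\infty$.
\end{itemize}

The first proposition is a duality relation for the neutral model, with a remainder that accounts for the drift. Expectation with respect to the dual process started at $\alpha$ is denoted by $\bE_\alpha$, and expectation with respect to $u$ by $\E$.

\begin{proposition}\label{prop:dual}
There is a Markov process $(\alpha_s)$ on designs, with $|\alpha_s|$ non-increasing, that has the following property. For each bounded $f$ there are functions $f_s$ and $f_s^{y,i}$ of a sample with design $\alpha_s$, determined by $f$ and the dual evolution, such that $\|f_s\|\le\|f\|$, $\|f_s^{y,i}\|\le2\|f\|$, and every $u$ with drift $\beta$ satisfies
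\begin{equation}\label{duality}
\begin{aligned}
\E F(u(t);\alpha,f)={}&\bE_\alpha\E F(u(0);\alpha_t,f_t)\\
&+\int_0^t\bE_\alpha\int\sum_{i\in I}\E\big[\beta_i(t-s,y)F(u(t-s);\alpha_s,f_s^{y,i})\big]\alpha_s(dy)\,ds.
\end{aligned}
\end{equation}
\end{proposition}

When $u$ is a solution, (S1) and (S2) show that the factor $\beta_i(t-s,y)$ can be read from an additional sample with design $\gamma^y_m$, with $m$ large. This is the branching step. Its cost is measured by the weight
\[
H_t(\alpha)=\bE_\alpha\exp\Big(\lambda\int_0^t|\alpha_s|\,ds\Big)\in[1,\infty),
\]
where $\lambda\ge1$ is a parameter. Differentiating $s\mapsto\exp(\lambda\int_s^t|\alpha_r|dr)$ and using the Markov property yields
\begin{equation}\label{Hidentity}
H_t(\alpha)=1+\lambda\int_0^t\bE_\alpha\big[|\alpha_s|H_{t-s}(\alpha_s)\big]ds.
\end{equation}
The second proposition shows that, for short times, the cost does not grow with $m$.

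\begin{proposition}\label{prop:weight}
There is a constant $\kappa\ge1$ such that, for all $m$ and $y$,
\begin{equation}\label{cdi}
\bE_{\gamma_m^y}|\alpha_s|\le\kappa s^{-1/2},\qquad0<s\le1.
\end{equation}
Furthermore, for all $t\le T:=(8\kappa\lambda)^{-2}$ and all designs $\alpha$,
\begin{equation}\label{weight}
H_t(\gamma_m^y)\le2,\qquad H_t(\alpha\oplus\gamma_m^y)\le2H_t(\alpha).
\end{equation}
\end{proposition}

Thus a branching step costs a fixed factor, while the integration in \eqref{duality} gains the factor $1/\lambda$, by \eqref{Hidentity}. Uniqueness will follow by taking $\lambda$ large.

\section{The neutral dual processes}\label{neutral}

In this section Propositions \ref{prop:dual} and \ref{prop:weight} are proved, separately in the two cases.

\subsection{Wright-Fisher noise}

The dual process is Shiga's system of coalescing Brownian motions, with one system for each locus. The genes move as independent Brownian motions. Two genes $j<k$ of the same locus coalesce at rate $d\ell^{jk}_s$, where
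\[
\ell_s^{jk}=\int_0^s\delta_0(x_j(r)-x_k(r))\,dr
\]
is half the semimartingale local time of $x_j-x_k$ at $0$. At a coalescence, gene $k$ is removed and the current function is restricted to the set $\{\eta_k=\eta_j\}$. This operation on a pair $\zeta=(\alpha,f)$ is denoted by $C_{jk}$, and the resulting process by $\zeta_s=(\alpha_s,f_s)$.

For $i\in I_{l_k}$, let $f^{k,i}$ be $f$ with its $k$th argument fixed at $i$. For other $i$, let $f^{k,i}=0$. At a fixed time $s>0$ the positions are almost surely distinct, and $f_s^{y,i}$ stands for $f_s^{k,i}$, where $k$ is the gene at $y$.

\begin{proof}[Proof of Proposition \ref{prop:dual} in case (WF)]
Put $h(t,\zeta)=\E F(u(t);\zeta)$ and
\[
g(t,\zeta)=\E\sum_\eta f(\eta)\sum_k\beta_{\eta_k}(t,x_k)\prod_{j\ne k}u_{\eta_j}(t,x_j)
=\sum_{k,i}\E\big[\beta_i(t,x_k)F(u(t);\alpha,f^{k,i})\big].
\]
The second equality holds because the frequencies at locus $l_k$ sum to one. Both functions are bounded in $t$ and the positions, and $h$ is continuous. If $l_j=l_k$ and $x_j=x_k=y$, the definition of $D$ gives
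\[
\sum_\eta f(\eta)D_{\eta_j\eta_k}(w(y))\prod_{r\ne j,k}w_{\eta_r}(x_r)=F(w;C_{jk}\zeta)-F(w;\zeta).
\]
Let $\zeta^0_s$ be the process in which the genes move without coalescing. Apply It\^o's formula to $\sum_\eta f(\eta)\prod_kZ_{\eta_k}(r,x_k)$, use \eqref{mild}, take expectations and put $s=t-r$. The result is
\begin{equation}\label{volterra}
h(t,\zeta)=\bE\Big[h(0,\zeta_t^0)+\int_0^tg(t-s,\zeta_s^0)ds+\sum_{j<k}\int_0^t\big\{h(t-s,C_{jk}\zeta_s^0)-h(t-s,\zeta_s^0)\big\}d\ell_s^{jk}\Big],
\end{equation}
where the sum is over pairs at the same locus. Here we used that the mean of an integral with respect to $d\ell_s^{jk}$ is the integral with respect to $\delta_0(y_j-y_k)\prod_rp_s(x_r-y_r)dy_r\,ds$.

Since \eqref{volterra} holds for all $(t,\zeta)$, the Markov property shows that $h(t-s,\zeta^0_s)$ plus the integrals in \eqref{volterra}, taken up to time $s$, is a martingale. Let $\ell=\sum_{j<k}\ell^{jk}$, which has finite moments. Integration by parts against $e^{-\ell_s}$ gives
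\[
h(t,\zeta)=\bE\Big[e^{-\ell_t}h(0,\zeta_t^0)+\int_0^te^{-\ell_s}g(t-s,\zeta^0_s)ds+\sum_{j<k}\int_0^te^{-\ell_s}h(t-s,C_{jk}\zeta_s^0)d\ell_s^{jk}\Big].
\]
The function $\bE[h(0,\zeta_t)+\int_0^tg(t-s,\zeta_s)ds]$ satisfies the same recursion, by conditioning on the first coalescence. Since $C_{jk}$ removes a gene, the two functions agree by induction on the number of genes. This is \eqref{duality}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weight} in case (WF)]
Let $N_s$ be the number of survivors when infinitely many genes of one locus start at the same point. By \cite[Thm~1.4, Prop.~1.5]{BMS24}, $\sqrt sN_s$ converges in $L^1$ to a finite constant as $s\downarrow0$. As $N_s$ is non-increasing, $\bE N_s\le c_0s^{-1/2}$ on $(0,1]$ for some $c_0\ge1$. The first $m$ genes of this system form the system with $m$ genes. Hence \eqref{cdi} holds with $\kappa=Lc_0$, and it holds for every design concentrated at one point.

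The exponential moment is obtained by Khasminskii's argument \cite{Kh}, applied to the labels of the genes instead of to time. Start from $\gamma_m^y$. Let $\tau_k$ be the minimum of $T$ and the time at which gene $k$ is removed, so that $\int_0^T|\alpha_s|ds=\sum_k\tau_k$. Let $\mathcal G_k$ be generated by the entire evolution of the first $k$ genes. Lemma \ref{lem:coupling} in the Appendix, together with the bound just proved, gives
\[
\bE\Big[\sum_{j>k}\tau_j\,\Big|\,\mathcal G_k\Big]\le2\kappa\sqrt T=\frac1{4\lambda},\qquad k\ge0.
\]
Put $G_k=\bE[\exp(\lambda\sum_{j>k}\tau_j)\mid\mathcal G_k]$. Since $\tau_j$ is $\mathcal G_j$-measurable, telescoping yields
\[
G_k=1+\sum_{j>k}\bE\big[(e^{\lambda\tau_j}-1)G_j\mid\mathcal G_k\big].
\]
Moreover $e^{\lambda\tau_j}-1\le2\lambda\tau_j$, because $\lambda T\le1$. If $G_j\le2$ for all $j>k$, it follows that $G_k\le2$. As $G_{Lm}=1$, downward induction gives $H_T(\gamma^y_m)=G_0\le2$. Finally, Lemma \ref{lem:coupling} gives $H_t(\alpha\oplus\alpha')\le H_t(\alpha)H_t(\alpha')$, which completes the proof of \eqref{weight}.
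\end{proof}

\subsection{Branching noise}\label{sec:BR}

For non-negative $\varphi\in\cD$, let $V_s\varphi\in\cD$ be the solution of
\[
\partial_sv=\tfrac12\partial_x^2v-\tfrac12v^2,\qquad v(0)=\varphi.
\]
The dual process is deterministic, $\alpha_s=V_s\alpha$. Its mass is non-increasing, and $\alpha_s>0$ for $s>0$. By the cluster representation of super-Brownian motion, see \cite[Thm~II.7.2]{Perkins}, there is a kernel $R_s(y,d\mu)$ on the non-zero finite measures such that
\begin{equation}\label{cluster}
V_s\varphi(y)=\int\big(1-e^{-\ip{\mu}{\varphi}}\big)R_s(y,d\mu).
\end{equation}
Take the law of a Poisson process with intensity $\alpha(x)\mu(dx)$, restrict it to non-empty configurations, integrate with respect to $R_s(y,d\mu)$ and divide by $\alpha_s(y)$. By \eqref{cluster}, the result is a probability measure $Q_s(y,\cdot)$. Let $f_s(\eta)$ be the mean of $f$ after each point $(i,y)$ of $\eta$ has been replaced, independently, by a configuration of points of type $i$ with law $Q_s(y,\cdot)$. Put
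\[
f_s^{y,i}(\eta)=f_s(\eta+\delta_{(i,y)})-f_s(\eta).
\]

\begin{proof}[Proof of Proposition \ref{prop:dual} in case (BR)]
First let $f(\eta)=\prod_{(i,y)\in\eta}(1-g_i(y))$, with $g_i\in C_c^\infty(\R;[0,1])$, and put $v_i(s)=V_s(g_i\alpha)$. By \eqref{cluster}, $f_s$ has the same form, with $g_i$ replaced by $v_i(s)/\alpha_s$. Therefore
\[
F(w;\alpha_s,f_s)=e^{-\sum_i\ip{w_i}{v_i(s)}},\qquad
\alpha_s(y)F(w;\alpha_s,f_s^{y,i})=-v_i(s,y)F(w;\alpha_s,f_s).
\]
Let $Y_r=\sum_i\ip{u_i(r)}{v_i(t-r)}$. By It\^o's formula and the equation for $v_i$,
\[
e^{-Y_r}+\int_0^re^{-Y_{r'}}\sum_i\ip{\beta_i(r')}{v_i(t-r')}dr',\qquad r\le t,
\]
is a local martingale. It is bounded, and taking expectations gives \eqref{duality} for this $f$. These functions are closed under products, include the constant $1$, and generate the $\sigma$-field on finite configurations. Both sides of \eqref{duality} are linear in $f$ and continuous under bounded pointwise convergence. The monotone class theorem gives the general case.
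\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weight} in case (BR)]
Let $v=V_s\gamma_m^y$. The functions $2/s$ and $6/x^2$ solve the equation that defines $V$. By the maximum principle, $v(x)\le2/s$ everywhere, and $v(x)\le6(|x-y|-1/m)^{-2}$ for $|x-y|>1/m$. Since also $\int v\le m$,
\[
\int v\le\min\Big\{m,\frac4{ms}\Big\}+\frac{8\sqrt3}{\sqrt s}\le\frac{16}{\sqrt s}.
\]
Thus \eqref{cdi} holds with $\kappa=16$, and $H_T(\gamma_m^y)\le e^{1/4}$. By \eqref{cluster}, $V_s$ is subadditive, and \eqref{weight} follows.
\end{proof}

For later use, compare $v$ on the set $|x-y|\ge2$ with the solution $6e^{2s-2(|x-y|-2)}$ of the heat equation. This gives
\begin{equation}\label{tail}
\sup_m\int e^{|x|}V_s\gamma_m^y(x)\,dx<\infty,\qquad s>0,\ y\in\R.
\end{equation}

\section{Well-posedness for measurable drifts}\label{main}

\begin{theorem}\label{thm:main}
Consider \eqref{SPDE} in case (WF) or (BR). Let $b$ be Borel measurable with $|b|\le K$, where $K\ge1$.
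\begin{itemize}
\item[(i)] Two solutions with the same initial law have the same law on $C([0,\infty),\cC)$.
\item[(ii)] Let $u$ and $\tilde u$ be solutions with the same initial law and with Borel drifts $b$ and $\tilde b$, both bounded by $K$. For $t\le(64\kappa K)^{-2}$ and Borel $\phi:\cS^n\to[-1,1]$,
\[
\big|\E\phi(u(t,x_1),\dots,u(t,x_n))-\E\phi(\tilde u(t,x_1),\dots,\tilde u(t,x_n))\big|\le\frac{2^{n-1}}{K}\sup|b-\tilde b|.
\]
\item[(iii)] If $b$ is inward, a solution exists for every initial state in $\cC$.
\item[(iv)] If uniformly bounded inward Borel drifts $b^n$ converge pointwise to $b$, and the initial states converge in $\cC$, then the solutions converge in law.
\end{itemize}
\end{theorem}

No continuity or monotonicity of the interaction is assumed. For a single equation, the theorem leads to a complete classification of bounded drifts.

\begin{corollary}\label{cor}
Let $b$ be bounded and Borel measurable. Equation \eqref{scalarWF} has a $[0,1]$-valued solution, unique in law, for every continuous initial state if and only if $b(0)\ge0\ge b(1)$. Equation \eqref{scalarBR} has a non-negative solution, unique in law, for every initial state in $\cC$ if and only if $b(0)\ge0$.
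\end{corollary}

The uniqueness proof depends on the integrability of the bound \eqref{cdi} at $s=0$. The next result shows that, for stable branching, this integrability is also necessary. Let $d\ge1$, $1<p\le2$ and $p<1+2/d$. The last condition is the one under which super-Brownian motion with $p$-stable branching has a density, see \cite{Fl}. Consider
\begin{equation}\label{stable}
\partial_tu=\tfrac12\Delta u+b(t,x,u)+u^{1/p}\dot{\mathcal L},\qquad x\in\R^d,
\end{equation}
where $\dot{\mathcal L}$ is spectrally positive $p$-stable white noise, Gaussian if $p=2$. A solution is an adapted c\`adl\`ag process $X$, with values in the measures that integrate $e^{-|x|}$, that has two properties. First, $X_t(dx)=u(t,x)dx$ almost surely, for almost every $t$. Second,
\begin{equation}\label{stableMP}
e^{-\ip{X_t}{\varphi_t}}+\int_0^te^{-\ip{X_s}{\varphi_s}}\Big\{\ip{X_s}{\partial_s\varphi_s+\tfrac12\Delta\varphi_s-\tfrac12\varphi_s^p}+\ip{b(s,\cdot,u(s))}{\varphi_s}\Big\}ds
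\end{equation}
is a local martingale for every non-negative $\varphi\in C^{1,2}$ that decays with these derivatives faster than every exponential in $x$, locally uniformly in time.

\begin{theorem}\label{thm:stable}
If $p>1+2/(d+2)$, then for every bounded Borel $b$, two solutions of \eqref{stable} with the same initial law have the same law. If $p\le1+2/(d+2)$, then for $b(z)=\one_{\{z>0\}}$ there are two solutions with $X_0=0$ and different laws.
\end{theorem}

On the line, the threshold is $p=5/3$. Theorem \ref{thm:stable} concerns uniqueness only; existence for general $b$ and $p<2$ is not claimed. Bounded intervals and measurable initial states, which are covered in \cite{KT} under \eqref{onesided}, are not considered in Theorem \ref{thm:main}.

\section{Proofs of the main results}\label{proofs}

\subsection{Proof of Theorem \ref{thm:main}, parts (i) and (ii)}\label{sec:unique}

Let $u,\tilde u$ be as in (ii). Put $\eps=\sup|b-\tilde b|$, $\lambda=8K$ and $T=(8\kappa\lambda)^{-2}$, and define
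\[
\Gamma_t(\alpha)=\sup_{\|f\|\le1}\big|\E F(u(t);\alpha,f)-\E F(\tilde u(t);\alpha,f)\big|,\qquad
\Theta=\sup_{t\le T}\sup_\alpha\frac{\Gamma_t(\alpha)}{H_t(\alpha)}.
\]
Note that $\Theta\le2$.

Fix $r\le T$, a design $\alpha$, a point $y$ and functions $f^i$ with $\|f^i\|\le2$. We claim that every Borel $c:\cS\to\R^I$ with $|c|\le K$ satisfies
\begin{equation}\label{step}
\Big|\sum_i\E\big[c_i(u(r,y))F(u(r);\alpha,f^i)\big]-\sum_i\E\big[c_i(\tilde u(r,y))F(\tilde u(r);\alpha,f^i)\big]\Big|\le4K\Theta H_r(\alpha).
\end{equation}
Assume first that $c$ is continuous. The function
\[
g_m(\eta,\eta')=\sum_ic_i(\hat z_m(\eta'))f^i(\eta)
\]
of two samples, with designs $\alpha$ and $\gamma_m^y$, is bounded by $2K$. By (S1) and \eqref{weight}, its means under $u(r)$ and $\tilde u(r)$ differ by at most
\[
2K\Gamma_r(\alpha\oplus\gamma_m^y)\le4K\Theta H_r(\alpha).
\]
Letting $m\to\infty$ and using (S2) gives \eqref{step}. A Borel $c$ can be approximated by continuous functions with the same bound, in $L^1$ of the sum of the laws of $u(r,y)$ and $\tilde u(r,y)$. This proves the claim.

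Now subtract the identities \eqref{duality} for $u$ and $\tilde u$, with $\|f\|\le1$. The initial terms cancel. Replacing $\tilde b$ by $b$ changes the integrand by at most $2\eps$. Apply \eqref{step} with $r=t-s$, the design $\alpha_s$ and $c=b(t-s,y,\cdot)$. Since $H\ge1$, it follows from \eqref{Hidentity} that, for $t\le T$,
\[
\Gamma_t(\alpha)\le(4K\Theta+2\eps)\int_0^t\bE_\alpha\big[|\alpha_s|H_{t-s}(\alpha_s)\big]ds\le\Big(\frac\Theta2+\frac\eps{4K}\Big)H_t(\alpha).
\]
As $\Theta$ is finite, $\Theta\le\eps/(2K)$.

By \eqref{weight}, the design $\gamma_m^{x_1}\oplus\dots\oplus\gamma_m^{x_n}$ has weight at most $2^n$. Applying $\phi$ to the $n$ vectors $\hat z_m$ and letting $m\to\infty$ proves (ii) for continuous $\phi$. The Borel case follows by approximation as above.

If $\tilde b=b$, then (ii) shows that $u(t)$ and $\tilde u(t)$ have the same law for $t\le T$. Let $0=t_0<t_1<\cdots$ have increments at most $T$, and assume that the two solutions have the same joint law at $t_0,\dots,t_k$. Reweight both probability measures by the same bounded, strictly positive function of these values, normalised to have mean one. The processes shifted by $t_k$ are then solutions with drift $b(t_k+\cdot,\cdot,\cdot)$ and the same initial law. Hence they have the same law at time $t_{k+1}-t_k$. As the weight is arbitrary, the joint laws at $t_0,\dots,t_{k+1}$ agree. Induction proves (i). \qed

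\subsection{Proof of Theorem \ref{thm:main}, parts (iii) and (iv)}

To pass to the limit in a discontinuous drift, the one-point laws must be controlled by a single measure.

\begin{lemma}\label{lem:dom}
Let $u^n$ be solutions with drifts bounded by $K$ and deterministic initial states that converge in $\cC$. For all $t>0$, $x\in\R$ and $\eps>0$, there is a finite measure $\nu$ on $\cS$ such that
\begin{equation}\label{dom}
\E\phi(u^n(t,x))\le\nu(\phi)+\eps
\end{equation}
for all $n$ and all Borel $\phi:\cS\to[0,1]$. The same bound holds for every limit in law of the $u^n$.
\end{lemma}

\begin{proof}
Choose $0<\delta\le\min\{t,1\}$ with $4K\kappa\sqrt\delta\le\eps/2$. Apply \eqref{duality} on $[t-\delta,t]$, with $\alpha=\gamma_m^x$ and $f=\phi\circ\hat z_m$. By \eqref{cdi},
\begin{equation}\label{restart}
\E F(u^n(t);\gamma_m^x,f)\le\bE_{\gamma_m^x}\E F(u^n(t-\delta);\alpha_\delta,f_\delta)+\eps/2.
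\end{equation}
Let $A$ be a large constant. In case (WF), the first term on the right is at most $\nu_m(\phi)+\kappa\delta^{-1/2}/A$, where
\[
\nu_m(\phi)=\bE_{\gamma_m^x}\Big[\one_{\{|\alpha_\delta|\le A\}}\sum_\eta f_\delta(\eta)\Big].
\]
This defines a measure on $\cS$ of mass at most $M^A$.

In case (BR), let $w^A$ be the state with all coordinates equal to $A$. Truncating the coordinates of $w$ at $A$ changes the sample with probability at most $\sum_i\ip{(w_i-A)^+}{\alpha_\delta}$. The law of the truncated sample has density at most $e^{MA|\alpha_\delta|}$ with respect to the law of the sample from $w^A$. Therefore
\[
F(w;\alpha_\delta,f_\delta)\le\nu_m(\phi)+\frac1A\sum_i\ip{w_i^2}{\alpha_\delta},\qquad
\nu_m(\phi)=e^{MA|\alpha_\delta|}F(w^A;\alpha_\delta,f_\delta).
\]
The masses of $\nu_m$ are bounded, by \eqref{cdi}. For $w=u^n(t-\delta)$, the mean of the second term is at most $C/A$, uniformly in $n$ and $m$, by \eqref{moments} and \eqref{tail}.

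In both cases, $A$ can be fixed so that the right side of \eqref{restart} is at most $\nu_m(\phi)+\eps$. The measures $\nu_m$ do not depend on $n$. Let $\nu$ be a vague limit along a subsequence. By (S2), \eqref{dom} holds for continuous $\phi$ with compact support, and for such $\phi$ it passes to limits in law. It extends to Borel $\phi$ by approximation in $L^1$ of the sum of $\nu$ and the law in question.
\end{proof}

\begin{lemma}\label{lem:closed}
In the setting of Lemma \ref{lem:dom}, assume that the drifts $b^n$ converge pointwise to $b$. Then the laws of $u^n$ are tight, and every limit is a solution with drift $b$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:tight} and Skorokhod's representation, it may be assumed that $u^n\to u$ almost surely. Fix $t>0$ and $x$, and omit them from the notation. Given $\eps$, take $\nu$ from Lemma \ref{lem:dom} and a continuous $c$ with $|c|\le K$ and $\nu(|c-b|)\le\eps$. Then
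\[
\E|b^n(u^n)-b(u)|\le\nu(|b^n-c|)+\E|c(u^n)-c(u)|+\nu(|c-b|)+4K\eps.
\]
By dominated convergence, the upper limit is at most $(2+4K)\eps$. Since $\eps$ is arbitrary, the last part of Lemma \ref{lem:tight} applies.
\end{proof}

\begin{lemma}\label{lem:lip}
If $b$ is bounded, Lipschitz and inward, a solution exists for every initial state in $\cC$.
\end{lemma}

\begin{proof}
Define a Lipschitz retraction $\pi$ from the affine hull of $\cS$ onto $\cS$ as follows. In case (WF), $\pi_i(z)=z_i^+/\sum_{j\in I_l}z_j^+$ for $i\in I_l$. In case (BR), $\pi_i(z)=z_i^+$. Let $\sigma_n(r)=\min\{nr,\sqrt r,n\}$. Consider the equation with drift $b(t,x,\pi(u))$, in which the noise of $u_i$ is, respectively,
\[
\sum_{j\in I_l\setminus\{i\}}\sigma_n\big(\pi_i(u)\pi_j(u)\big)\dot W_{ij}
\qquad\text{or}\qquad\sigma_n(\pi_i(u))\dot W_i.
\]
The white noises are independent, except that $W_{ji}=-W_{ij}$. Take a bounded Lipschitz initial state in $\cC$. The coefficients are bounded, Lipschitz and parallel to the affine hull. Picard iteration therefore gives a continuous solution with values in the hull. On bounded time intervals it has bounded moments and satisfies the usual estimate
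\[
\E|u(t,x)-u(t,y)|^4\le C|x-y|^2.
\]

To see that $u_i\ge0$, fix $\theta>0$. Let $\psi\in C^2$ be convex, with bounded derivatives, zero on $[-\theta,\infty)$ and positive elsewhere. Put $U=\chi_\eps*u_i$. Let $\beta_i$ be the drift of $u_i$, and $a_i$ the density of its quadratic variation. Where $u_i\le0$, we have $\beta_i\ge0$ and $a_i=0$. By It\^o's formula,
\[
\E\psi(U(t,x))=\int_0^t\E\Big[\tfrac12\psi'(U)\partial_x^2U+\psi'(U)\,\chi_\eps*\beta_i+\tfrac12\psi''(U)\,\chi_\eps^2*a_i\Big](s,x)\,ds.
\]
The first term is at most $\frac12\partial_x^2[\psi(U)]$. In the two convolutions, a point $y$ contributes positively only if $|x-y|\le\eps$, $U(s,x)<-\theta$ and $u_i(s,y)>0$. This event has probability at most $C\theta^{-4}\eps^2$. As $\int\chi_\eps^2=O(1/\eps)$, the last two terms have mean at most $C'\eps$. Integrate against $\rho=1/\cosh$, which satisfies $\rho''\le\rho$. Gronwall's inequality gives $\int\E\psi(U(t,x))\rho(x)dx=O(\eps)$. Letting $\eps\to0$ and then $\theta\to0$ shows that $u_i\ge0$.

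Hence $u$ takes values in $\cS$, where $\pi$ is the identity. Its covariance $D^n$ satisfies the assumptions of Lemma \ref{lem:tight}. Let $n\to\infty$, with bounded Lipschitz initial states that converge in $\cC$ to the given one. Since $b$ is continuous, Lemma \ref{lem:tight} provides a solution.
\end{proof}

It remains to reach all inward Borel drifts by pointwise limits. In case (WF), for functions $q_{ij}(t,x,z)\in[0,K]$, put
\[
b[q]_i=\sum_{j\in I_l\setminus\{i\}}\big(q_{ji}\one_{\{z_j>0\}}-q_{ij}\one_{\{z_i>0\}}\big),\qquad i\in I_l.
\]
In case (BR), put $b[q]_i=q_i'-q_i''\one_{\{z_i>0\}}$, with $q_i',q_i''\in[0,K]$. Every inward $b$ with $|b|\le K$ is of this form. Indeed, one may take $q_{ij}=b_i^-b_j^+/\sum_{k\in I_l}b_k^+$, with $0/0=0$, in the first case, and $q'=b^+$, $q''=b^-$ in the second.

Let $\mathcal Q$ be the class of Borel $q$ for which the equation with drift $b[q]$ has a solution from every initial state. If $q$ is Lipschitz, replacing each $\one_{\{z_i>0\}}$ by $\min\{1,nz_i\}$ gives uniformly bounded inward Lipschitz drifts that converge pointwise to $b[q]$. Thus $q\in\mathcal Q$, by Lemmas \ref{lem:lip} and \ref{lem:closed}. By Lemma \ref{lem:closed}, $\mathcal Q$ is also closed under pointwise limits of sequences. On a metric space, the smallest class of $[0,K]$-valued functions that contains the Lipschitz functions and is closed under such limits is the class of Borel functions. Applying this to one coordinate of $q$ at a time proves (iii). Part (iv) follows from Lemma \ref{lem:closed} and part (i). \qed

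\subsection{Proof of Corollary \ref{cor}}

Equation \eqref{scalarWF} is case (WF) for the pair $(u,1-u)$, with drift $(b,-b)$, and \eqref{scalarBR} is case (BR) with one type. Sufficiency follows from Theorem \ref{thm:main}.

For necessity, let $u$ be a solution with $u(0)\equiv0$. Apply \eqref{duality} with $\alpha=\gamma_m^x$, where $f$ is the indicator that the sample contains the first type. The initial term vanishes. Letting $m\to\infty$ and using \eqref{cdi} gives
\[
\mathbb P(u(t,x)>0)\le C\sqrt t,\qquad t\le1,\ x\in\R.
\]
By the mild form,
\[
0\le\E u(t,x)=\int_0^t\int p_{t-s}(x-y)\,\E b(u(s,y))\,dy\,ds\le b(0)t+C't^{3/2}.
\]
Hence $b(0)\ge0$. For \eqref{scalarWF}, the same argument applied to $1-u$ gives $b(1)\le0$. \qed

\subsection{Proof of Theorem \ref{thm:stable}}

Put $a=1/(p-1)$, so that $a>d/2$. The condition $p>1+2/(d+2)$ is equivalent to $a<1+d/2$. Let $V_s$ now be the semigroup of $\partial_sv=\frac12\Delta v-\frac12v^p$ on $\R^d$. The representation \eqref{cluster} remains valid, see \cite[Ch.~3]{DP}.

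Assume that $a<1+d/2$. A sample from $X_t$ is a Poisson process with intensity $\alpha(x)X_t(dx)$. The proof of \eqref{duality} in Section \ref{sec:BR} applies, with \eqref{stableMP} in place of It\^o's formula. Let $\chi_\eps$ be a smooth mollifier on $\R^d$ supported in the ball of radius $\eps$, and set
\[
\gamma_m^y=m\chi_\eps(\cdot-y),\qquad\text{where }\eps^{d-2a}=m.
\]
The equation for $v$ has a solution $c_1s^{-a}$, and a solution $c_2r^{-2a}$ on any half-space, where $r$ is the distance to its boundary. The maximum principle gives
\[
V_s\gamma_m^y(x)\le C\min\big\{s^{-a},\,((|x-y|-\eps)^+)^{-2a}\big\}.
\]
For $s\ge\eps^2$, the integral of the right side is at most $C's^{d/2-a}$, because $2a>d$. For $s\le\eps^2$, the mass of $V_s\gamma^y_m$ is at most $m\le s^{d/2-a}$. This power of $s$ is integrable at $0$. Consequently, for $\lambda=8K$, \eqref{weight} holds for some $T>0$.

Property (S2) holds whenever $y$ is a Lebesgue point of the density. By Fubini's theorem, for almost every $(r,y)$ this is almost surely the case for both solutions. Thus \eqref{step} holds outside a null set of $(r,y)$ that does not depend on $\alpha$, $f^i$ or $c$. This suffices, because $\alpha_s(dy)\,ds$ is absolutely continuous. The argument of Section \ref{sec:unique} gives $\Theta=0$. Taking $f$ to be the indicator of the empty sample shows that the two solutions have the same Laplace functional at each time $t\le T$. The restarting argument of Section \ref{sec:unique} then gives uniqueness in law.

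Assume next that $a\ge1+d/2$ and $b(z)=\one_{\{z>0\}}$. The zero process is a solution. Let $X$ be the superprocess started at $0$ with immigration given by Lebesgue measure. It is a sum of independent processes with immigration on unit cubes, and it satisfies \eqref{stableMP} with $b$ replaced by $1$, see \cite[Ch.~9]{Li}. The Laplace functional of $X_t$ is $\exp(-\int_0^t\ip{V_s\varphi}{1}ds)$. By \eqref{cluster}, $X_t$ is distributed as the sum of the atoms of a Poisson process with intensity
\[
\Pi=\int_0^t\int_{\R^d}R_s(y,\cdot)\,dy\,ds.
\]
Since $a>d/2$, the process without immigration is almost surely absolutely continuous at each fixed positive time, see \cite{Fl}. The same is therefore true of $\Pi$-almost every $\mu$, and of $X_t$. Let $\mu(x)$ denote the lower density of $\mu$ along balls centred at $x$.

The scaling $V_s\varphi(x)=s^{-a}V_1(s^a\varphi(\sqrt s\,\cdot))(x/\sqrt s)$ shows that $R_s(0,\cdot)$ is $s^{-a}$ times the image of $R_1(0,\cdot)$ under the map that dilates space by $\sqrt s$ and multiplies mass by $s^a$. Together with translation invariance, this gives, for some $c\in(0,\infty]$,
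\[
\Pi\{\mu(x)>0\}=\int_0^t\int\mathrm{Leb}\{y:\mu(y)>0\}\,R_s(0,d\mu)\,ds=c\int_0^ts^{d/2-a}ds=\infty.
\]
Hence $u(t,x)>0$ almost surely, for every $t>0$ and $x$. It follows that $b(u)=1$ almost everywhere, so that $X$ is a second solution. \qed

\section{Examples and the role of locality}\label{examples}

For one locus and two alleles, the drifts
\[
-z^q(1-z)\quad(0<q<\tfrac12),\qquad-\one_{\{z>0\}},\qquad\one_{\{0<z<1\}}\operatorname{sign}(2z-1)
\]
satisfy neither \eqref{onesided} nor the condition of \cite{MMR}. By Corollary \ref{cor}, each of them gives a well posed equation. For \eqref{scalarBR}, the corollary covers threshold rules such as $\one_{\{z>1\}}-\one_{\{0<z\le1\}}$, a strong Allee effect that is outside the class of \cite{MW}.

For two loci with two alleles, let $v_1$ and $v_2$ be the frequencies of the first alleles. The pairwise selection of \cite{FHK} gives $v_1$ the drift $v_1(1-v_1)(J_1v_2-J_2(1-v_2))$. Theorem \ref{thm:main} allows this to be replaced, for instance, by
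\[
J_1\one_{\{v_2>0,\ v_1<1\}}-J_2\one_{\{v_2=0,\ v_1>0\}},\qquad J_1,J_2\ge0,
\]
so that the mere presence of an allele at one locus decides the direction of the drift at the other.

It is essential that the drift depends on the local value of the solution. Consider
\[
\partial_tu=\tfrac12\partial_x^2u+\chi(x)\one_{\{u(t,\cdot)\not\equiv0\}}+\sqrt u\,\dot W,\qquad u(0)\equiv0.
\]
The zero process is a solution. Super-Brownian motion with immigration density $\chi$ is another, because four times its total mass is a squared Bessel process of dimension $4$, which is positive for all $t>0$. In terms of the dual process, a large sample from an interval has of order $1/s$ ancestors at time $s$, and this rate is not integrable.

\section{Appendix}

The monotone coupling used in the proof of Proposition \ref{prop:weight} is a version of the usual colouring argument for coalescing particles.

\begin{lemma}\label{lem:coupling}
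In case (WF), start the dual process from $\alpha\oplus\alpha'$. Then the genes of $\alpha$ evolve as the dual process started from $\alpha$. Let $\mathcal G$ be generated by their entire evolution, and let $N'_s$ be the number of surviving genes of $\alpha'$. For every non-decreasing $\Phi\ge0$,
\[
\bE_{\alpha\oplus\alpha'}\Big[\Phi\Big(\int_0^tN_s'\,ds\Big)\,\Big|\,\mathcal G\Big]\le\bE_{\alpha'}\Phi\Big(\int_0^t|\alpha_s|\,ds\Big).
\]
\end{lemma}

\begin{proof}
A coalescence removes the gene that comes later in the list, which proves the first assertion. The genes of $\alpha'$ move independently and coalesce with each other. In addition, each of them is removed at the rate given by its local times $\ell$ with the surviving genes of $\alpha$ at the same locus.

Now take two independent dual processes, started from $\alpha$ and from $\alpha'$. Call all genes of the second process active at time $0$. Using additional independent clocks, make an active gene inactive at the rate given by its local times with the surviving genes of the first process at the same locus. Inactive genes continue to move and coalesce. When two genes of the second process coalesce, the survivor is active if at least one of the two was active.

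Consider the unordered collection of loci and positions of the active genes. Two coalescing genes have the same locus and the same position. Hence a coalescence that involves an inactive gene leaves this collection unchanged, and its members continue as independent Brownian motions. The collection loses a member only when two active genes coalesce or when an active gene becomes inactive. These events occur at the rates described in the first paragraph.

There are finitely many events in total. Applying the strong Markov property at each of them shows that the first process and the collection of active genes have the same joint law as the genes of $\alpha$ and the collection of surviving genes of $\alpha'$. At all times, the number of active genes is at most the size of the second process. Since the second process is independent of the first, the inequality follows.
\end{proof}

\end{document}
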